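\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\biRic}{biRic}
\DeclareMathOperator{\Sect}{Sect}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Positive biRicci curvature and virtually free groups}
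\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed Riemannian manifold with positive biRicci curvature has virtually free fundamental group, in every dimension. All finitely generated virtually free groups occur. More generally, a complete simply connected manifold with bounded geometry and uniformly positive biRicci curvature is quasi-isometric to a tree and has finite Urysohn $1$-width. The width bound was known up to dimension five, and without bounded geometry it is known to fail from dimension six on.
\end{abstract}

\maketitle

\section{Introduction}

By the Bonnet--Myers theorem, a closed manifold with positive Ricci curvature has finite fundamental group. Positive biRicci curvature, introduced by Shen--Ye \cite{SY96}, is a related condition that leaves room for one long direction. It holds on $\mathbb S^1\times\mathbb S^{n-1}$ and is preserved by connected sums \cite{SY97}, so it allows free fundamental groups. In this paper we show that, up to finite index, it allows no others.

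Let $(M^n,g)$ be a connected Riemannian manifold without boundary, with $n\geq3$. For orthonormal vectors $e,e'\in T_xM$ one sets
\[
\biRic(e,e'):=\Ric(e,e)+\Ric(e',e')-\Sect(e\wedge e').
\]
This number depends only on the plane $e\wedge e'$, and lower bounds on $\biRic$ are meant to hold for all planes. A group is \textit{virtually free} if it has a free subgroup of finite index. The \textit{Urysohn $1$-width} of $M$ is at most $W$ if there is a continuous map from $M$ to a graph whose fibers have diameter at most $W$.

For $n\leq5$, Xu \cite{Xu23} proved that complete simply connected manifolds with $\biRic\geq1$ have finite Urysohn $1$-width. See also Ma \cite{Ma24}, who applied such a bound to fundamental groups of closed manifolds of dimension $4$ and $5$, following \cite{RW10}. For $n\geq6$, Xu constructed counterexamples to the width bound. Mazurowski--Wang--Yao \cite{MWY25} conjectured an obstruction to positive $m$-intermediate curvature on closed manifolds, and proved it for $n\leq5$ and for most $m$ when $n=6$. For $m=2$ their conjecture says that $\biRic>0$ is impossible if the universal cover has $H_n=H_{n-1}=0$. Brendle--Hirsch--Johne \cite{BHJ24} ruled out positive biRicci curvature on $\mathbb T^2\times X^{n-2}$ for $n\leq7$, by a method that needs classes in $H^1$. Further results in dimensions $6$ and $7$, under Ricci lower bounds, are in \cite{Swe26}. To our knowledge, for $n\geq7$ it was not known whether the fundamental group can have exactly one end.

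Our main result answers this question with no restriction on the dimension.

\begin{theorem}\label{thm:closed}
Let $n\geq3$, and let $(M^n,g)$ be a closed Riemannian manifold with $\biRic>0$. Then $\pi_1(M)$ is virtually free.
\end{theorem}

It is obtained by applying the following statement to the universal cover.

\begin{theorem}\label{thm:tree}
For every $n\geq3$ and $K\geq1$ there is $W=W(n,K)$ with the following property. Let $(M^n,g)$ be a smooth complete Riemannian manifold with $H^1(M;\Z)=0$ and
\begin{equation}\label{eq:hyp}
\biRic\geq1,\qquad |\Sect|\leq K,\qquad \inj\geq K^{-1}.
\end{equation}
If a point $o$ lies on a minimizing geodesic from $p$ to $q$, then every path from $p$ to $q$ meets $B(o,W)$. In particular, $M$ is quasi-isometric to a tree, and its Urysohn $1$-width is at most $6W+4$.
\end{theorem}

These statements are sharp in the following respects.
\begin{enumerate}
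\item Every finitely generated virtually free group is the fundamental group of some closed manifold with $\biRic>0$; see Remark \ref{rmk:groups}. Thus Theorem \ref{thm:closed} characterizes these fundamental groups.
\item In Theorem \ref{thm:tree} the assumption on $H^1$ cannot be dropped (Remark \ref{rmk:neck}). For $n\geq7$, bounded geometry cannot be replaced by a lower sectional curvature bound (Remark \ref{rmk:collapse}).
\end{enumerate}
The sectional term in the definition of $\biRic$ also matters. Chen--Zhang \cite{CZ26} recently showed that Theorem \ref{thm:closed} fails under the condition $\Ric(e,e)+\Ric(e',e')>0$.
\smallskip

The proof builds on the surface-capturing method that Antonelli--Pozzetta--Xu \cite{APX24} used for their spectral splitting theorem. They work with Gromov's $\mu$-bubbles \cite{Gro96}, with prescribed mean curvature close to zero as in \cite{Zhu23}. They perturb the weight in the area functional, leaving the metric unchanged, to force the bubbles through a chosen region. Density estimates then let them draw a conclusion in that region alone. We follow this scheme with two changes: the capturing comes from an energy comparison, and we capture a whole family of bubbles at once.

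Let us explain why one bubble is not enough. If $\biRic\geq1$, a stable $\mu$-bubble $\Sigma^{n-1}$ with small mean curvature satisfies
\begin{equation}\label{eq:intro-spectral}
\lambda_1(-\Delta_\Sigma+\Ric_\Sigma)\geq\tfrac12 .
\end{equation}
This bounds the diameter of $\Sigma$ when the coefficient $1$ of the Laplacian is below the threshold $\frac4{n-2}$ that appears in \cite{Xu23,APX24}, that is, when $n\leq5$. For $n\geq7$, even the hyperbolic space $\mathbb H^{n-1}$ satisfies \eqref{eq:intro-spectral}. So we need information beyond stability.

To get it, we add a small constant $\tau$ to the prescribed mean curvature. The bubbles $\Omega_\tau$ increase with $\tau$, and their speed is bounded below by the solution of a Jacobi equation with right-hand side $1$. We show that if $\p\Omega_\tau$ extends to distance $L$ from one of its points, then the speed near that point is exponentially large in $L$ (Proposition \ref{prop:speed}). On the other hand, we minimize in a tube of radius about $L$ around a geodesic, with a slowly varying weight. The weight forces all the bubbles to cross the geodesic within a segment of length $O(L)$. They cannot move along this segment at exponential speed for a fixed range of $\tau$. Hence some bubble cuts the geodesic with a piece of bounded size. Using monotonicity in a parameter to bound a derivative is a familiar device; compare \cite{Str88,AW90,CMS23}.
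\smallskip

Theorem \ref{thm:closed} has the following consequence. Its first item is the case $m=2$ of the conjecture in \cite{MWY25}, for all $n$.

\begin{corollary}\label{cor:obstruction}
Let $M^n$ be a closed manifold with $\biRic>0$, and let $\widetilde M$ be its universal cover.
\begin{enumerate}
\item Either $\widetilde M$ is compact, or $H_{n-1}(\widetilde M;\Z)\neq0$.
\item If $M$ is oriented, it has no map of nonzero degree to a product $N\times X$ of closed oriented manifolds with $N$ aspherical and $\dim N\geq2$.
\end{enumerate}
\end{corollary}

For example, if $N$ is a closed quaternionic hyperbolic manifold of real dimension at least $8$, then $N\times\mathbb S^k$ has no metric with $\biRic>0$. For $k\geq2$ this manifold has positive scalar curvature, and all its finite covers have $b_1=0$.
\smallskip

\textbf{Organization.} Section \ref{sec:prelim} contains the facts on $\mu$-bubbles that we need. The theorems and the corollary are proved in Section \ref{sec:main}. The examples are in Section \ref{sec:sharp}.

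\section{Preliminaries}\label{sec:prelim}

In this section and the next, $(M^n,g)$ is complete and satisfies \eqref{eq:hyp}. The letters $C,c$ denote positive constants that depend only on $n,K$ and may change from line to line. We write $|\cdot|$ for both volume and area.

We have $cr^n\leq|B(x,r)|\leq Cr^n$ for $r\leq2$, and $|B(x,R)|\leq e^{CR}$ for $R\geq1$. Balls of a uniform radius carry harmonic coordinates with uniform $C^{1,\alpha}$ bounds on $g$ \cite{JK82}. For each $1$-Lipschitz function $\rho_0$ there is a smooth function $\rho$ with
\begin{equation}\label{eq:smoothing}
|\rho-\rho_0|\leq1,\qquad|\D\rho|+|\D^2\rho|\leq C.
\end{equation}
Indeed, take $\rho=\sum\rho_0(x_i)\chi_i$, where $\{\chi_i\}$ is a partition of unity with uniform $C^2$ bounds, subordinate to a cover of bounded multiplicity by small balls centered at the $x_i$.

For a set $\Omega$ of locally finite perimeter, $\p^*\Omega$ is the reduced boundary and $\p\Omega$ is the support of the perimeter measure. We identify $\Omega$ with the open set of points near which it has full measure. Then $M\setminus\p\Omega$ is the disjoint union of the open sets $\Omega$ and $M\setminus(\Omega\cup\p\Omega)$.

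Let $w>0$ and $h$ be smooth functions on $M$. We always assume that, for some $\eps\leq1$,
\begin{equation}\label{eq:small}
|\D\log w|+|\D^2\log w|+|h|+|\D h|\leq\eps .
\end{equation}
Given an open set $T\subset M$, we call $\Omega$ a \textit{$(w,h)$-bubble in $T$} if it minimizes
\[
\int_{\p^*\Omega}w-\int_\Omega hw
\]
with respect to modifications compactly supported in $T$. We write $\Sigma:=\p^*\Omega\cap T$. We denote by $\nu$, $\II$, $H$ its outer unit normal, second fundamental form and mean curvature.

\begin{lemma}\label{lem:density}
There is $\Lambda=\Lambda(n,K)\geq1$ such that every $(w,h)$-bubble $\Omega$ in $T$ has the following properties.
\begin{enumerate}
\item $\Sigma$ is a smooth hypersurface, relatively open in $\p\Omega$. The singular set $(\p\Omega\cap T)\setminus\Sigma$ is empty if $n\leq7$, and has Hausdorff dimension at most $n-8$ otherwise.
\item If $y\in\p\Omega$, $B(y,2)\subset T$ and $r\leq1$, then $cr^{n-1}\leq|\Sigma\cap B(y,r)|\leq Cr^{n-1}$.
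\item If $R\geq1$ and $B(x,R+2)\subset T$, then $|\Sigma\cap B(x,R)|\leq e^{\Lambda R}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (1) and (2) are the standard regularity and density theorems for almost minimizers of the perimeter; see \cite[Chapters 21, 26--28]{Mag12} and \cite[Lemma 2.3]{APX24}. The constants in (2) depend only on a bound for $h$, on the local oscillation of $\log w$, and on the local isoperimetric and volume constants of $M$. These are uniform by \eqref{eq:hyp} and \eqref{eq:small}. For (3), a maximal $1$-separated subset of $\p\Omega\cap B(x,R)$ has at most $e^{CR}$ points, and we apply (2) at each of them.
\end{proof}

The next lemma says that bubbles have no thin necks. It is a weak form of the Poincar\'e inequality of Bombieri--Giusti \cite{BG72}. A \textit{median} of $f$ on a set is a number $m$ such that $\{f\leq m\}$ and $\{f\geq m\}$ each occupy at least half of the set.

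\begin{lemma}\label{lem:neck}
There are $r_0\in(0,\frac14]$ and $C_0$, depending only on $n,K$, such that the following holds. Let $\Omega$ be a $(w,h)$-bubble in $T$, and let $y,y'\in\p\Omega$ satisfy $\dist(y,y')<2r_0$ and $B(y,4)\subset T$. Let $f\in W^{1,2}(\Sigma\cap B(y,1))$, and let $m,m'$ be medians of $f$ on $\Sigma\cap B(y,r_0)$ and $\Sigma\cap B(y',r_0)$. Then
\[
|m-m'|^2\leq C_0\int_{\Sigma\cap B(y,1)}|\D f|^2 .
\]
\end{lemma}

\begin{proof}
Otherwise, for every $j\geq4$ there is a counterexample $M_j,\Omega_j,y_j,y_j',f_j$ with $r_0=1/j$ and $C_0=j^n$. After an affine change and a truncation of $f_j$, we may assume that $0\leq f_j\leq1$, that the energy of $f_j$ is at most $j^{-n}$, that $f_j=0$ on half of $\Sigma_j\cap B(y_j,1/j)$, and that $f_j=1$ on half of $\Sigma_j\cap B(y_j',1/j)$.

Multiply distances by $j$, and normalize the weight to be $1$ at $y_j$. The energy of $f_j$ in $B(y_j,j)$ is now at most $j^{-3}$. By Lemma \ref{lem:density}(2), the sets $\{f_j=0\}$ and $\{f_j=1\}$ both have area at least some fixed $c_1>0$ in $B(y_j,3)$.

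In harmonic coordinates centered at $y_j$, the metrics, the weights and the prescribed mean curvatures converge in $C^1_{\rm loc}$ to the Euclidean metric, to $1$ and to $0$. We apply the compactness and $\eps$-regularity theorems for almost minimizers (see \cite{Mag12}, and \cite{DS02,DPM15} for variable coefficients). Along a subsequence, $\Omega_j$ converges to a perimeter minimizer $E\subset\R^n$, the perimeter measures converge, and near each compact subset of $\p^*E$ the boundaries converge as $C^1$ graphs.

The hypersurface $\p^*E$ is connected. Indeed, an area-minimizing boundary in $\R^n$ is indecomposable \cite{BG72}, and each component of $\p^*E$ is a cycle because the singular set is $\mathcal H^{n-2}$-null. Choose a connected smooth domain $O\Subset\p^*E$ with $|\p^*E\cap B(0,4)\setminus O|<c_1/4$. For large $j$, the graph over $O$ covers $\Sigma_j\cap B(y_j,3)$ up to a set of area $c_1/2$. Viewed as functions on $O$, the $f_j$ thus take each of the values $0$ and $1$ on a set of area at least $c_1/4$, while their energies tend to zero. This contradicts the Poincar\'e inequality on $O$.
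\end{proof}

The first variation formula gives $H+\p_\nu\log w-h=0$ on $\Sigma$. Under a normal variation of speed $u$, the derivative of $H+\p_\nu\log w-h$ is $-\cL u$, where
\[
\cL u:=\Delta_\Sigma u+\langle\D_\Sigma\log w,\D_\Sigma u\rangle+\big(|\II|^2+\Ric(\nu,\nu)-\D^2\log w(\nu,\nu)+\p_\nu h\big)u .
\]
We remove the drift by writing
\begin{equation}\label{eq:conjugate}
\begin{gathered}
\cL u=w^{-1/2}(\Delta_\Sigma+V)(w^{1/2}u),\\
V:=|\II|^2+\Ric(\nu,\nu)-\D^2\log w(\nu,\nu)+\p_\nu h-w^{-1/2}\Delta_\Sigma w^{1/2}.
\end{gathered}
\end{equation}
The biRicci bound enters only through the next lemma, whose computation goes back to \cite{SY96}.

\begin{lemma}\label{lem:jacobi}
There is $\eps_1=\eps_1(n)\in(0,1]$ such that, if \eqref{eq:small} holds with $\eps\leq\eps_1$, then every $(w,h)$-bubble satisfies
\begin{equation}\label{eq:stability}
\int_\Sigma|\D\psi|^2-V\psi^2\geq0\quad\text{for all compactly supported }\psi\in W^{1,2}(\Sigma),
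\end{equation}
and
\begin{equation}\label{eq:ricci}
\Ric_\Sigma\geq\tfrac12-V .
\end{equation}
\end{lemma}

\begin{proof}
The second variation gives $-\int_\Sigma u\,\cL u\,w\geq0$, which is \eqref{eq:stability} for $\psi=w^{1/2}u$. Let $e$ be a unit vector tangent to $\Sigma$, and let $b:=H-\II(e,e)$ be the trace of $\II$ on the orthogonal complement of $e$. By the Gauss equation,
\[
\begin{aligned}
\Ric_\Sigma(e,e)+|\II|^2+\Ric(\nu,\nu)&=\biRic(e,\nu)+|\II|^2-|\II(e,\cdot)|^2+H\,\II(e,e)\\
&\geq1+\frac{b^2}{n-2}+H(H-b)\;\geq\;1+\frac{6-n}{4}H^2 .
\end{aligned}
\]
We have $|H|\leq\eps$ and $\Delta_\Sigma\log w=\operatorname{tr}_\Sigma\D^2\log w-H\p_\nu\log w$. So the last three terms of $V$ are bounded by $C(n)\eps$, and \eqref{eq:ricci} follows for small $\eps$.
\end{proof}

The last lemma of this section bounds from below the speed at which a bubble moves when $h$ increases.

\begin{lemma}\label{lem:barrier}
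Let $\Omega$ be a $(w,h)$-bubble in $T$. For all small $t>0$, let $\Omega^t\supset\Omega$ be a $(w,h+t)$-bubble in $T$. Let $U\Subset\Sigma$ be open with smooth boundary, and let $u\in C^\infty(\overline U)$ satisfy
\begin{equation}\label{eq:subsolution}
u\geq0,\qquad u|_{\p U}=0,\qquad-\cL u\leq1 .
\end{equation}
Then, for every open set $B\subset M$,
\[
\liminf_{t\to0^+}\frac{|(\Omega^t\setminus\Omega)\cap B|}{t}\geq\frac12\int_{U\cap B}u .
\]
\end{lemma}

\begin{proof}
Suppose that a smooth hypersurface touches $\p\Omega^t$ from inside $\Omega^t$ at a point $z\in T$. A tangent cone of $\Omega^t$ at $z$ is minimizing and contains a half-space, so it is a half-space, and $z$ is a regular point. Comparing second fundamental forms, we find that the touching hypersurface satisfies
\begin{equation}\label{eq:touch}
H+\p_\nu\log w-h\geq t\qquad\text{at }z.
\end{equation}
In particular $\Sigma$ does not meet $\p\Omega^t$, so $\overline U\subset\Omega^t$.

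Let $U_s$ be the normal graph of $su$ over $\overline U$. For $t$ small and $0\leq s\leq t/2$, on $U_s$ we have
\[
H+\p_\nu\log w-h=-s\cL u+O(s^2)<t .
\]
If one of these graphs met $\p\Omega^t$, the first one to do so would touch it from inside at a point where $u>0$. This contradicts \eqref{eq:touch}. Hence
\[
\big\{\exp_y(s\nu):y\in U,\ 0<s<tu(y)/2\big\}\subset\Omega^t\setminus\Omega
\]
for small $t$, and Fatou's lemma gives the claim.
\end{proof}

\section{The quasi-tree theorem}\label{sec:main}

We first prove the speed estimate, and then Theorem \ref{thm:tree}, Theorem \ref{thm:closed} and Corollary \ref{cor:obstruction}.

Let $r_0$ be as in Lemma \ref{lem:neck}. A \textit{chain} is a finite sequence of points of $\p\Omega$ in which consecutive points are at distance less than $2r_0$. Its length is the sum of these distances. For $x\in\p\Omega$, let $Z_x$ be the set of points joined to $x$ by a chain. The sets $Z_x$ partition $\p\Omega$, and distinct ones are at distance at least $2r_0$. So any union of them is closed in $M$.

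\begin{proposition}\label{prop:speed}
There are $\eps_0,\kappa,L_0>0$, depending only on $n,K$, such that the following holds. Let $\Omega$ be a $(w,h)$-bubble in $T$, where \eqref{eq:small} holds with $\eps=\eps_0$. Let $L\geq L_0$, and let $x\in\p\Omega$ satisfy
\[
B(x,L+10)\subset T,\qquad Z_x\not\subset B(x,L+2).
\]
Then there are $U$ and $u$ as in \eqref{eq:subsolution} with $\int_{U\cap B(x,1)}u\geq e^{\kappa L}$.
\end{proposition}

\begin{proof}
All integrals, norms and derivatives are taken on $\Sigma$. With $\Lambda$ and $\eps_1$ as in Lemmas \ref{lem:density} and \ref{lem:jacobi}, set
\[
k:=\Lambda+1,\qquad s_1:=k^2+1,\qquad\theta:=\frac1{4s_1-1},\qquad\eps_0:=\min\{\eps_1,\theta\},\qquad R:=\frac{L}{2k}.
\]
We take $L_0$ so large that $1\leq R\leq L-4$.

For $y\in\p\Omega$, let $d(y)\in[0,\infty]$ be the infimum of the lengths of chains from $x$ to $y$. Then $d\geq\dist(x,\cdot)$. Moreover $|d(y)-d(y')|\leq\dist(y,y')$ whenever $y,y'\in Z_x$ are at distance less than $2r_0$. Hence the sets $\{d\leq r\}$ are compact, $|\D d|\leq1$ on $\Sigma\cap Z_x$, and by Lemma \ref{lem:density}(3)
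\begin{equation}\label{eq:growth}
|\Sigma\cap\{d<r\}|\leq e^{\Lambda r}\qquad\text{for }1\leq r\leq L+2 .
\end{equation}
Put $\Sigma_L:=\Sigma\cap\{d<L\}$ and $S:=\Sigma\cap B(x,2r_0)$. Note that $d<1$ on $S$ and $|S|\leq C$.
\smallskip

\textit{Step 1: a function with definite flux.}
Fix a smooth function $\xi:M\to[0,1]$, supported in $B(x,2r_0)$, with $\xi=1$ on $B(x,r_0)$ and $|\D\xi|\leq C_1:=2/r_0$. Let $\mathcal W$ be the space of functions in $W^{1,2}(\Sigma)$ that vanish almost everywhere outside $\Sigma_L$. Consider
\[
E:=\inf_{f\in\mathcal W}\int|\D f|^2+\xi(1-f)^2 .
\]
By truncation and the direct method there is a minimizer $f$ with $0\leq f\leq1$. It satisfies
\begin{equation}\label{eq:EL}
\int\langle\D f,\D\zeta\rangle=\int\xi(1-f)\zeta\qquad\text{for all }\zeta\in\mathcal W .
\end{equation}
So $f$ is smooth in $\Sigma_L$, where $\Delta f=-\xi(1-f)$. Taking $\zeta=f$ gives $E=\int\xi(1-f)\leq C$. Taking $\zeta=\min\{1,(R+1-d)_+\}$ then gives
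\begin{equation}\label{eq:flux}
E\leq\int_{\{R<d<R+1\}}|\D f| .
\end{equation}

We claim that
\begin{equation}\label{eq:capacity}
E\geq cL^{-2}.
\end{equation}
By assumption, $d$ takes a finite value at least $L+2$. It changes by less than $1$ at each step of a chain, so there is $y$ with $L+1\leq d(y)<L+2$. Take a chain from $x$ to $y$ of length less than $L+2$. Whenever two consecutive steps have total length less than $2r_0$, delete the point between them. We end with a chain in $B(x,L+2)$ that has at most $CL$ steps.

Now $f=0$ on $\Sigma\cap B(y,r_0)$. Applying Lemma \ref{lem:neck} at each step, we see that a median $m$ of $f$ on $\Sigma\cap B(x,r_0)$ satisfies $m\leq CL\sqrt E$. On the other hand, $f\leq m$ on half of $\Sigma\cap B(x,r_0)$, so $E\geq c(1-m)^2$ by Lemma \ref{lem:density}(2). These two bounds imply \eqref{eq:capacity}.
\smallskip

\textit{Step 2: resolvents of the Jacobi operator.}
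For $U\Subset\Sigma_L$ open with smooth boundary, let $J_U$ be the operator $-\Delta-V$ on $U$ with Dirichlet conditions. It is nonnegative by \eqref{eq:stability}. For $s>0$ define
\begin{equation}\label{eq:resolvent}
G^U_s:=(J_U+s)^{-1}\chi_S=\int_0^\infty e^{-st}\,e^{-tJ_U}\chi_S\,\mathrm dt ,
\end{equation}
extended by zero outside $U$. By the parabolic maximum principle, the integrand is nonnegative and increases with $U$. Also $\|G_s^U\|_2\leq|S|^{1/2}/s$. So along an exhaustion of $\Sigma_L$ the functions $G_s^U$ increase to a function $G_s\in L^2\cap C^1(\Sigma_L)$, which solves $(-\Delta-V+s)G_s=\chi_S$ weakly.

We use Agmon's estimate \cite{Agm82}. Write $G=G^U_{s_1}$ and test its equation with $e^{2kd}G$. This gives
\[
\int|\D(e^{kd}G)|^2-V(e^{kd}G)^2+\int\big(s_1-k^2|\D d|^2\big)e^{2kd}G^2=\int_Se^{2kd}G .
\]
By \eqref{eq:stability} and the choice of $s_1$, we get $\|e^{kd}G\|_2\leq C$. By \eqref{eq:growth} we have $\int_{\Sigma_L}e^{-2\Lambda d}\leq C$. So the Cauchy--Schwarz inequality yields
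\begin{equation}\label{eq:crude}
\int_{\Sigma_L}e^{d}\,G_{s_1}\leq C .
\end{equation}

Since $\frac12=\frac{1-\theta}4+\theta s_1$, H\"older's inequality in \eqref{eq:resolvent} gives $G_{1/2}\leq G_{1/4}^{1-\theta}G_{s_1}^\theta$. Set
\[
A:=\int_{\Sigma_L}e^{-\theta d/2}\,G_{1/4}<\infty .
\]
Using H\"older's inequality again, together with \eqref{eq:crude}, we obtain
\begin{equation}\label{eq:interpolation}
\int_{\Sigma_L}e^{\theta d/2}\,G_{1/2}\leq\int_{\Sigma_L}\big(e^{-\theta d/2}G_{1/4}\big)^{1-\theta}\big(e^dG_{s_1}\big)^\theta\leq CA^{1-\theta}.
\end{equation}
\smallskip

\textit{Step 3: comparison of $|\D f|$ with $G_{1/2}$.}
We combine Bochner's formula with stability, as in \cite{CSZ97,LW04}. In $\Sigma_L$ we have $\D\Delta f=\xi\D f-(1-f)\D\xi$. So Bochner's formula, Kato's inequality and \eqref{eq:ricci} give
\[
\Delta|\D f|\geq\big(\tfrac12-V\big)|\D f|-C_1\chi_S
\]
weakly in $\Sigma_L$. Therefore $(-\Delta-V+\frac12)(|\D f|-C_1G_{1/2})\leq0$. Define
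\[
\psi:=\big(|\D f|-C_1G_{1/2}\big)_+\leq|\D f| .
\]
Let $\eta$ be Lipschitz with compact support in $\Sigma_L$. Testing the last differential inequality with $\eta^2\psi$, and applying \eqref{eq:stability} to $\eta\psi$, we find
\begin{equation}\label{eq:caccioppoli}
\frac12\int\eta^2\psi^2\leq\int|\D\eta|^2\psi^2 .
\end{equation}

We claim that \eqref{eq:caccioppoli} holds for $\eta:=(e^{-d/2}-e^{-(L-1)/2})_+$. For $n\leq7$ this function has compact support in $\Sigma_L$. For $n\geq8$, the singular points in $\{d\leq L-1\}$ form a compact $\mathcal H^{n-5}$-null set. Given $\alpha>0$, cover it by finitely many balls $B(z_i,r_i)$ centered on it, with $r_i\leq\frac14$ and $\sum r_i^{n-5}<\alpha$. Take $\zeta=\chi^2f$ in \eqref{eq:EL}, where $\chi$ is a standard cutoff between $B(z_i,2r_i)$ and $B(z_i,4r_i)$. Since $0\leq f\leq1$, Lemma \ref{lem:density}(2) gives
\[
\int_{B(z_i,2r_i)}|\D f|^2\leq Cr_i^{n-3}.
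\]
Let $\beta:=\min_i\beta_i$, where $\beta_i:M\to[0,1]$ is $r_i^{-1}$-Lipschitz, vanishes on $B(z_i,r_i)$, and equals $1$ outside $B(z_i,2r_i)$. Then $\beta\eta$ has compact support in $\Sigma_L$, and
\[
\int|\D\beta|^2\psi^2\leq C\sum r_i^{n-5}\leq C\alpha .
\]
As $\alpha\to0$ we have $\beta\to1$ pointwise on $\Sigma$. So \eqref{eq:caccioppoli} for $\beta\eta$ implies the claim.

Since $|\D\eta|\leq\frac12(\eta+e^{-(L-1)/2})$, we deduce
\[
\tfrac1{\sqrt2}\|\eta\psi\|_2\leq\tfrac12\|\eta\psi\|_2+\tfrac12e^{-(L-1)/2}\sqrt E ,
\]
and hence $\|\eta\psi\|_2\leq Ce^{-L/2}$. On $\{d<R+1\}$ we have $\eta\geq ce^{-R/2}$. So by \eqref{eq:growth} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:remainder}
\int_{\{d<R+1\}}\psi\leq Ce^{(kR-L)/2}=Ce^{-L/4}.
\end{equation}
\smallskip

\textit{Step 4: conclusion.}
We insert $|\D f|\leq C_1G_{1/2}+\psi$ into \eqref{eq:flux}. By \eqref{eq:capacity}, \eqref{eq:interpolation} and \eqref{eq:remainder},
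\[
cL^{-2}\leq Ce^{-\theta R/2}A^{1-\theta}+Ce^{-L/4}.
\]
If $L_0$ is large, this forces $A\geq4e^{\theta R/4}=4e^{\kappa L}$, where $\kappa:=\theta/(8k)$.

Choose $U$ in the exhaustion with $\int_Ue^{-\theta d/2}G^U_{1/4}\geq A/2$. Multiplying $w$ by a constant, assume $w(x)=1$. Define
\[
u:=w^{-1/2}\big(J_U+\tfrac14\big)^{-1}w^{1/2}.
\]
This function is smooth on $\overline U$, nonnegative, and zero on $\p U$. By \eqref{eq:conjugate} it satisfies $-\cL u=1-u/4\leq1$. By \eqref{eq:small} and $\eps_0\leq\theta$, we have $w^{1/2}\geq e^{-\theta d/2}$ on $U$, and $w^{1/2}\leq2$ on $S$. Since $J_U$ is self-adjoint,
\[
2\int_{U\cap S}u\geq\int_{U\cap S}w^{1/2}u=\int_Uw^{1/2}\,G^U_{1/4}\geq\frac A2\geq2e^{\kappa L}.
\]
As $S\subset B(x,1)$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
Let $\sigma:[-a,b]\to M$ be the unit speed minimizing geodesic with $\sigma(-a)=p$, $\sigma(0)=o$ and $\sigma(b)=q$. Apply \eqref{eq:smoothing} to $\rho_0:=\dist(p,\cdot)-a$, which satisfies $\rho_0(\sigma(t))=t$. For $\delta>0$ and $\tau\in[0,\delta]$ define
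\[
w:=\exp\Big(\delta\sqrt{1+\rho^2}\Big),\qquad h_\tau:=\tau-\frac{2\delta\rho}{\sqrt{1+\rho^2}} .
\]
Fix $\delta=\delta(n,K)$ so small that $w$ and all the $h_\tau$ satisfy \eqref{eq:small} with $\eps=\eps_0$. Note that
\begin{equation}\label{eq:sign}
h_\tau\geq\delta/2\ \text{ on }\{\rho\leq-2\},\qquad h_\tau\leq-\delta/2\ \text{ on }\{\rho\geq2\}.
\end{equation}
Let $L\geq L_0$ be a constant, to be chosen at the end in terms of $n,K$. The constants $C,c$ below do not depend on $L$.
\smallskip

\textit{Step 1: a monotone family of bubbles.}
Let $T:=\{\dist(\cdot,\sigma)<L+10\}$. The set $\overline T\cap\{|\rho|\leq2\}$ is contained in $B(o,2L+24)$, so its volume is at most $e^{CL}$. By the coarea formula, $\rho$ has a regular value $s\in(-1,1)$ with $|\{\rho=s\}\cap\overline T|\leq e^{CL}$. Put $\Omega_*:=\{\rho<s\}$. Among sets of locally finite perimeter that agree with $\Omega_*$ outside $\overline T$, consider
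\[
\cP_\tau(\Omega):=\int_{\p^*\Omega\cap\overline T}w-\int_M(\chi_\Omega-\chi_{\Omega_*})\,h_\tau w .
\]
Since $\overline T$ is compact, the direct method gives a minimizer $\Omega_\tau$ for each $\tau$. It is a $(w,h_\tau)$-bubble in $T$. For $\tau<\tau'$, submodularity of the weighted perimeter gives
\[
\cP_\tau(\Omega_\tau\cap\Omega_{\tau'})+\cP_{\tau'}(\Omega_\tau\cup\Omega_{\tau'})\leq\cP_\tau(\Omega_\tau)+\cP_{\tau'}(\Omega_{\tau'})-(\tau'-\tau)\int_{\Omega_\tau\setminus\Omega_{\tau'}}w .
\]
By minimality, the last integral vanishes. Thus $\Omega_\tau\subset\Omega_{\tau'}$.
\smallskip

\textit{Step 2: capturing.}
From $\cP_\tau(\Omega_\tau)\leq\cP_\tau(\Omega_*)$ and \eqref{eq:sign} we obtain
\begin{equation}\label{eq:energy}
\int_{\p^*\Omega_\tau\cap\overline T}w+\frac\delta2\int_{(\Omega_\tau\triangle\Omega_*)\cap\{|\rho|\geq2\}}w\leq e^{CL}.
\end{equation}
On $B(\sigma(t),2)$ we have $|\rho-t|\leq3$, and so $w\geq e^{\delta(|t|-3)}$. Let $|t|\geq5$. If $\p\Omega_\tau$ meets $B(\sigma(t),1)$, the first term in \eqref{eq:energy} is at least $ce^{\delta|t|}$, by Lemma \ref{lem:density}(2). If $B(\sigma(t),1)\subset\Omega_\tau\triangle\Omega_*$, the same holds for the second term. So there is $C_2=C_2(n,K)$ such that neither happens for $|t|\geq D:=C_2L$. It follows that, for all $\tau\in[0,\delta]$,
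\begin{equation}\label{eq:captured}
\sigma(t)\in\Omega_\tau\ \text{ if }t\leq-D,\qquad\sigma(t)\notin\Omega_\tau\cup\p\Omega_\tau\ \text{ if }t\geq D .
\end{equation}

Set $W:=D+L+2$. Suppose, for a contradiction, that a path $\gamma$ from $p$ to $q$ avoids $B(o,W)$. Then $a,b\geq W$. By \eqref{eq:captured}, each $\p\Omega_\tau$ separates $p$ from $q$.
\smallskip

\textit{Step 3: every bubble has a long piece through $\sigma$.}
Fix $\tau$. Let $Z$ be the union of the sets $Z_x$ over $x\in\sigma\cap\p\Omega_\tau$, and let $Z':=\p\Omega_\tau\setminus Z$. These sets are closed and disjoint, so we have the Mayer--Vietoris sequence
\[
H_1(M)\longrightarrow H_0(M\setminus\p\Omega_\tau)\longrightarrow H_0(M\setminus Z)\oplus H_0(M\setminus Z').
\]
The middle group is free abelian and $\operatorname{Hom}(H_1(M),\Z)=H^1(M;\Z)=0$. So the first map is zero and the second is injective. The class $[p]-[q]$ is nonzero in the middle group. It vanishes in $H_0(M\setminus Z')$, because $\sigma$ avoids $Z'$. Hence $Z$ separates $p$ from $q$, and $\gamma$ meets $Z$. By \eqref{eq:captured} and the choice of $W$, there is a point
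\[
x\in\sigma([-D,D])\cap\p\Omega_\tau\qquad\text{with}\qquad Z_x\not\subset B(x,L+2).
\]
\smallskip

\textit{Step 4: conclusion.}
Let $B$ be the open $1$-neighborhood of $\sigma([-D,D])$, and set $v(\tau):=|\Omega_\tau\cap B|$. This function is nondecreasing, and $0\leq v\leq|B|\leq CL$. By Step 3, Proposition \ref{prop:speed} and Lemma \ref{lem:barrier},
\[
\liminf_{t\to0^+}\frac{v(\tau+t)-v(\tau)}t\geq\frac12e^{\kappa L}\qquad\text{for every }\tau\in[0,\delta).
\]
A nondecreasing function is differentiable almost everywhere, and its increment is at least the integral of its derivative. Therefore
\[
\frac\delta2\,e^{\kappa L}\leq v(\delta)-v(0)\leq CL .
\]
This is false once $L=L(n,K)$ is large enough, which proves the first assertion of the theorem.
\smallskip

By Manning's criterion \cite[Theorem 4.6]{Man05}, a geodesic metric space is quasi-isometric to a tree if any two points have a midpoint that lies within a uniform distance of every path joining them. So $M$ is quasi-isometric to a tree.

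For the width, fix $p\in M$ and cover $M$ by the connected components of the open sets $\{j-1<\dist(p,\cdot)<j+1\}$, for integers $j\geq0$. Let $y,y'$ lie in one such component, and let $o$ be the midpoint of a minimizing geodesic between them. A path from $y$ to $y'$ inside the component meets $B(o,W)$, so $\dist(p,o)\geq j-1-W$. The path from $y$ to $y'$ made of two minimizing geodesics through $p$ also meets $B(o,W)$, say at a point $z$ between $p$ and $y$. Then $\dist(p,z)\geq j-1-2W$, so $\dist(z,y)\leq2W+2$ and
\[
\dist(y,y')=2\dist(y,o)\leq6W+4 .
\]
The cover has multiplicity at most $2$, so its nerve is a graph. A subordinate partition of unity defines a map to the nerve, and each fiber lies in a member of the cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
After scaling, the universal cover of $M$ satisfies \eqref{eq:hyp} for some $K$. By Theorem \ref{thm:tree} and the \v Svarc--Milnor lemma, $\pi_1(M)$ is quasi-isometric to a tree. A finitely generated group with this property is virtually free; see, e.g., \cite{Ant11}.
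\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:obstruction}]
Let $\Gamma:=\pi_1(M)$, which is virtually free. If $\Gamma$ is infinite, it has at least two ends. Then $H_{n-1}(\widetilde M;\Z)\cong H^1_c(\widetilde M;\Z)\neq0$, which proves (1).

For (2), a map $M\to N\times X$ of nonzero degree is injective on rational cohomology. So the top class of $N$ pulls back to a nonzero class on $M$. Since $N$ is aspherical, the map $M\to N$ factors through $B\Gamma$ up to homotopy. But $H^j(\Gamma;\mathbb Q)=0$ for $j\geq2$, by transfer to a free subgroup of finite index. This is a contradiction.
\end{proof}

\section{Sharpness and examples}\label{sec:sharp}

We will use the following observation twice. Suppose that a tangent space splits orthogonally as $E\oplus F$, with $\dim E\geq2$, and that the curvature tensor is a sum $R'+R''$. Assume that $|R'|\leq C'$, and that $R'$ has biRicci curvature at least $\lambda>0$ on planes in $E$. Assume that $R''$ is a curvature tensor on $F$ with nonnegative sectional curvature and with Ricci curvature at least $\mu$. Any plane has an orthonormal basis whose $F$-components $v_1,v_2$ are orthogonal, with $|v_1|\geq|v_2|$. Since $R''(v_1,v_2,v_2,v_1)\leq\Ric''(v_2,v_2)$, on this plane
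\begin{equation}\label{eq:fiber}
\biRic\geq\lambda-C(n)C'|v_1|+\mu|v_1|^2\geq\lambda/2,
\end{equation}
provided that $\mu$ is large in terms of $n,\lambda,C'$.

\begin{remark}[Necks, and the assumption on $H^1$]\label{rmk:neck}
We recall the connected sum construction of \cite{SY97} in the case of round spheres, where it is explicit. Let $k\geq3$, and consider $\mathrm dt^2+b(t)^2g_{\mathbb S^{k-1}}$ with $(b')^2=1-z(b)$ and $b''=-z'(b)/2$. The radial and tangential sectional curvatures are $\kappa_1=z'/(2b)$ and $\kappa_2=z/b^2$. The biRicci curvature of any plane is a convex combination of
\[
(k-1)\kappa_1+(k-2)\kappa_2\qquad\text{and}\qquad2\kappa_1+(2k-5)\kappa_2 .
\]
These expressions are linear in $z$. They are positive for $z=b^2$, which is the unit sphere, and for $z=b^{-1/2}$.

Let $\chi\geq0$ be a cutoff function equal to $1$ near $b=0$, with support as small as we wish. For small $\eta>0$, both expressions are positive for $z=b^2+\eta\chi(b)b^{-1/2}$. Moreover $z(b_*)=1$ and $z'(b_*)<0$ at a point $b_*$ close to $\eta^2$. The solution with $b(0)=b_*$ and $b'(0)=0$ is even. It defines a rotationally symmetric neck with $\biRic>0$, which joins two unit spheres with small balls removed.

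Joining spheres along the edges of the grid $\Z^2$ and rescaling, we get a manifold that satisfies \eqref{eq:hyp} and is quasi-isometric to $\R^2$. So Theorem \ref{thm:tree} needs a topological assumption.
\end{remark}

\begin{remark}[All virtually free groups occur]\label{rmk:groups}
Let $\Gamma$ be finitely generated and virtually free. By \cite{KPS73}, it acts without inversions on a locally finite tree, with finite stabilizers and finite quotient. Orient the edges invariantly. Let $\pi:\Gamma\to Q$ be a finite quotient with free kernel, so that $\pi$ is injective on finite subgroups. Let $Q$ act on $\R^Q\oplus\R^4$ by the regular representation on the first summand and trivially on the second. Let $\mathbb S$ be the unit sphere of this space, and let $\iota$ be the reflection in the last coordinate.

For one edge $e$ in each orbit, choose $y_e\in\mathbb S$ to be a positive combination of the characteristic function of $\pi(\Gamma_e)$ and the last basis vector. Use different last coordinates for different orbits. The stabilizer of $y_e$ in $Q$ is exactly $\pi(\Gamma_e)$, so we may set $y_{\gamma e}:=\pi(\gamma)y_e$. Take a copy $\mathbb S_v$ of $\mathbb S$ for each vertex $v$, and let $\Gamma$ act by $\gamma(v,y)=(\gamma v,\pi(\gamma)y)$. For each edge $e$ from $v$ to $v'$, mark the points $y_e\in\mathbb S_v$ and $\iota y_e\in\mathbb S_{v'}$. The marked points on each $\mathbb S_v$ are distinct, because $\pi$ is injective on $\Gamma_v$.

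Join the two points of each edge by a fixed small neck from Remark \ref{rmk:neck}, using $\iota$ to identify the cross-sections. We obtain a simply connected manifold $X$ with $\biRic>0$, on which $\Gamma$ acts properly and cocompactly by isometries. Now embed $Q$ in some $SU(N)$ with $N\geq2$, and give $SU(N)$ a small bi-invariant metric. By \eqref{eq:fiber}, the product $X\times SU(N)$ has $\biRic>0$. The diagonal action of $\Gamma$ is free, since point stabilizers in $X$ are finite and so inject into $Q$. The quotient is a closed manifold with $\biRic>0$ and fundamental group $\Gamma$.
\end{remark}

\begin{remark}[Collapsing examples]\label{rmk:collapse}
The following example is in the spirit of those in \cite{Xu23}. Let $n\geq7$, let $r$ be the distance from a point in $\mathbb H^2$, and consider
\[
(M,g)=\big(\mathbb H^2\times\mathbb S^{n-2},\ g_{\mathbb H^2}+b^2g_{\mathbb S^{n-2}}\big),\qquad b:=\eta\,(\cosh r)^{-1/2}.
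\]
The quantities $|\D b|/b$ and $|\D^2b|/b$ are bounded independently of $\eta$, and $\Delta b/b=-\frac14-\frac34\cosh^{-2}r$. On the plane tangent to $\mathbb H^2$ we therefore have
\[
\biRic=-1-(n-2)\frac{\Delta b}b\geq\frac{n-6}4 .
\]
The curvature tensor is the sum of a bounded tensor and of the intrinsic curvature $b^{-2}\geq\eta^{-2}$ of the fibers. By \eqref{eq:fiber}, for small $\eta$ the biRicci curvature is uniformly positive. Thus $M$ is complete and simply connected, with sectional curvature bounded below and uniformly positive biRicci curvature. It is quasi-isometric to $\mathbb H^2$, and hence not to a tree.
\end{remark}

\end{document}
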